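\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}{Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\cL}{\mathcal L}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\tK}{\widetilde K}
\newcommand{\da}{\partial^\alpha}
\newcommand{\eps}{\epsilon}

\title{$C^m$ Interpolation with Nonconvex Range Restriction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $K\subset\R^D$ be a compact connected manifold, with or without boundary. Given a finite set $E\subset\R^n$ and $f:E\to K$, we seek an extension $F:\R^n\to K$ whose $C^m$ norm is least up to a constant factor. For every $m\ge1$, we prove that this problem obeys a finiteness principle if and only if $K$ is $(n-1)$-connected. For $n\ge3$ we determine its complexity for every $K$. The optimal norm can be found up to a constant factor in polynomial time if $\pi_j(K)$ is finite for $1<j<n-1$ and the Hurewicz maps in degrees $1$ and $n-1$ have finite kernels. In all other cases it is NP-hard to approximate within any constant factor. In particular, unless $\mathrm P=\mathrm{NP}$, the only closed manifolds that are tractable in every dimension are the homotopy tori.
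\end{abstract}

\tableofcontents

\section{Introduction}

Let $m,n\ge1$ be integers. For $F:\R^n\to\R^D$ of class $C^m$, put
\[
\|F\|_{C^m}:=\max_{|\alpha|\le m}\ \sup_{x\in\R^n}|\da F(x)|.
\]
Fix a compact connected $C^\infty$ submanifold $K\subset\R^D$, possibly with boundary. We translate $K$ so that $0\notin K$. This changes the norms of $K$-valued maps by a bounded amount and keeps them away from zero. A constant is \emph{controlled} if it depends only on $m$, $n$ and $K$. For $E\subset\R^n$ finite and $f:E\to K$, define
\[
\|f\|_{C^m(E,K)}:=\inf\{\|F\|_{C^m}: F(\R^n)\subset K,\ F|_E=f\}.
\]

\begin{problem}\label{prob}
Let $E\subset\R^n$ have $N$ points, and let $f:E\to K$.
\begin{enumerate}
\item[(A)] Compute $\|f\|_{C^m(E,K)}$ up to a controlled factor.
\item[(B)] Compute $F:\R^n\to K$ with $F|_E=f$ and $\|F\|_{C^m}\le C\|f\|_{C^m(E,K)}$, where $C$ is controlled.
\end{enumerate}
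\end{problem}

As in \cite{FK1,FK2}, computing $F$ means doing one-time work on the data and then returning the derivatives of $F$ up to order $m$ at any query point.

When $K$ is an interval, this is the range-restricted problem of Fefferman, Jiang and Luli \cite{FJL}, who solved it for $m=2$ with $O(N\log N)$ operations. One of their motivations is the avoidance of obstacles. The region left free by an obstacle, however, is rarely convex. Neither are the spaces in which phases, unit vectors, line fields and rotations take their values.

The existing theory depends on convexity. Without constraints, the finiteness principle conjectured by Brudnyi and Shvartsman \cite{BS} was proved by Fefferman \cite{F05}, and Fefferman and Klartag \cite{FK1,FK2} gave $O(N\log N)$ algorithms. Fefferman, Israel and Luli proved finiteness principles for convex targets \cite{FIL1} and for nonnegative interpolants \cite{FIL2}. Fefferman and Pegueroles \cite{FP} gave an algorithm for slightly enlarged convex targets. For manifold-valued data, approximation from dense samples is well developed; see \cite{GSY}. Here $E$ is arbitrary, and local solutions need not fit together.

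The first theorem says that this new difficulty is entirely of first order. Let $\cL(f)$ be the infimum of the Lipschitz constants of extensions $\R^n\to K$ of $f$. We write $A\approx B$ if $A/B$ is bounded above and below by controlled constants.

\begin{theorem}\label{thm.red}
There is $k^\sharp=k^\sharp(m,n)$ such that, for every finite $E$ and $f:E\to K$,
\[
\|f\|_{C^m(E,K)}\approx\max_{S\subset E,\ \#S\le k^\sharp}\|f\|_{C^m(S,K)}+\cL(f)^m.
\]
\end{theorem}

\begin{theorem}\label{thm.fp}
The following are equivalent.
\begin{enumerate}
\item[(A)] There are $k,C$ such that $\|f\|_{C^m(E,K)}\le C\max_{S\subset E,\,\#S\le k}\|f\|_{C^m(S,K)}$ for all finite $E\subset\R^n$ and all $f:E\to K$.
\item[(B)] $K$ is $(n-1)$-connected.
\end{enumerate}
\end{theorem}

Efficient algorithms exist well beyond the reach of the finiteness principle.

\begin{definition}
For $n\ge2$, we call $K$ \emph{$n$-tame} if $\pi_j(K)$ is finite for $1<j<n-1$, and the Hurewicz map $\pi_j(K)\to H_j(K;\Z)$ has finite kernel for $j=1$ and for $j=n-1$. Every $K$ is $1$-tame.
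\end{definition}

\begin{theorem}\label{thm.alg}
Suppose $K$ is $n$-tame.
\begin{enumerate}
\item[(A)] Problem \ref{prob}(A) can be solved with $CN^C$ operations.
\item[(B)] If $\partial K=\varnothing$ or $m=2$, Problem \ref{prob}(B) can be solved with $CN^C$ operations of one-time work and $C\log N$ operations per query.
\item[(C)] If in (B) the range $K$ is also $(n-1)$-connected, both parts of Problem \ref{prob} can be solved with $CN\log N$ operations of one-time work.
\end{enumerate}
\end{theorem}

The main result is that tameness is the exact boundary.

\begin{theorem}\label{thm.hard}
Suppose $n\ge3$ and $K$ is not $n$-tame. There is a controlled $M$ with the following property. For every $\kappa>1$ there is a finite set $V\subset K$ such that it is NP-hard, given a finite $E\subset\Q^n$ and $f:E\to V$, to distinguish
\[
\|f\|_{C^m(E,K)}\le M\qquad\text{from}\qquad\|f\|_{C^m(E,K)}>\kappa M.
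\]
\end{theorem}

\begin{corollary}\label{cor.torus}
Suppose $\partial K=\varnothing$. If $K$ is homotopy equivalent to a torus $T^r$, $r\ge0$, then Problem \ref{prob} can be solved in polynomial time for all $m$ and $n$. Otherwise it is NP-hard for all $m$ and all sufficiently large $n$.
\end{corollary}

These results hold for $m=1$ as well, so they also classify the Lipschitz extension problem for finite sets. Here are some examples; in the table $k\ge2$.

\begin{center}
\begin{tabular}{llll}
Range $K$&Finiteness principle&Polynomial time&NP-hard\\\hline
interval, ball&all $n$&all $n$&\\
circle, torus, annulus&$n=1$&all $n$&\\
$S^k$, or a $(k+1)$-ball with round holes&$n\le k$&$n\le k+1$&$n\ge k+2$\\
$\R P^2$&$n=1$&$n\le2$&$n\ge3$\\
$SO(3)$&$n=1$&$n\le4$&$n\ge5$\\
disc with two holes&$n=1$&$n=1$&$n\ge3$
\end{tabular}
\end{center}

Two points are not settled here. We do not know the complexity when $n=2$ and $\pi_1(K)$ has infinite commutator subgroup. When $\partial K\neq\varnothing$ and $m\ne2$, we compute the norm, but for the interpolant we only give a reduction to scalar nonnegative interpolation.

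We outline the proofs. A Lipschitz extension tells us which chart of $K$ to use near each point, and we patch scalar solutions in those charts (Section \ref{sec.red}). We build Lipschitz extensions on a grid from finitely many tiles (Sections \ref{sec.tiles} and \ref{sec.alg}). An infinite homotopy group in degree $1$ leads to a shortest path problem, and one in degree $n-1$ leads to a flow problem. The finite groups in between lead to coset constraints. In Sections \ref{sec.prelim}--\ref{sec.end} we show that each failure of tameness allows the data to encode Label Cover.

Our algorithms run on an idealized computer with exact real numbers. It can take integer parts, logarithms, exponentials, and roots of polynomials of bounded degree. It can evaluate finitely many fixed functions, such as the charts of $K$. Finite tables depending on $m,n,K$ are built into the program. Real arithmetic is used only for scalar problems, for rounding data to a grid, and for answering queries. The rest is combinatorial.

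Several ideas come from earlier work. Lipschitz extension into highly connected targets is classical \cite{Alm,LS}. Finite lists of maps on cells, and the rounding of real cochains, are tools of quantitative topology \cite{FW,CDMW}. Brady, Guth and Manin \cite{BGM} used lattice problems to prove hardness for Lipschitz maps from triangulated manifolds to a sphere. Lemma \ref{lem.gap} is in the spirit of \cite{ABSS}. Section \ref{sec.group} follows the polymorphism method \cite{BBKO,KOWZ}, and its use of quotients with infinite conjugacy classes follows \cite{FHTV}. O'Neill \cite{ON} found topological obstructions in a different Whitney problem, that of passing a manifold through a set.

\section{Notations}

A \emph{cell} is a closed face, of any dimension, of the unit grid of $\R^n$. We fix $*\in K$ and write $G=\pi_1(K)$ and $\pi_j=\pi_j(K)$. The universal cover is $\tK$, with base point $\tilde*$, and $G$ acts on it by deck transformations. The nearest point retraction $\Pi$ onto $K$ is Lipschitz near $K$. Lipschitz maps into Euclidean space are extended coordinatewise by McShane's formula, truncated so that no coordinate grows in sup norm.

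For $F:\R^n\to K$, let $[F]$ be the least $L\ge1$ such that $|\da F|\le L^{|\alpha|}$ for $1\le|\alpha|\le m$. Let $[f]$ be the infimum of $[F]$ over the extensions of $f$. Since $K$ is bounded, the Landau--Kolmogorov inequalities give
\begin{equation}\label{eq.LK}
\|F\|_{C^m}\approx[F]^m,\qquad\|f\|_{C^m(E,K)}\approx[f]^m.
\end{equation}

The kernel of $G\to H_1(K;\Z)$ is $[G,G]$. As $G$ is finitely generated, $[G,G]$ is finite if and only if the center of $G$ has finite index. In that case $Z\cong\Z^r$ denotes a central subgroup of finite index, and $K_Z=\tK/Z$. The classifying map $K_Z\to T^r$ has homotopy fiber $\tK$. Replacing $Z$ by $qZ$ multiplies the classes in $H^j(T^r)$ by $q^j$. So by \emph{shrinking} $Z$ we can remove any obstruction of finite order in the cohomology of $T^r$.

We use the following results on scalar functions. Here $J_x$ denotes the Taylor polynomial of degree $m-1$.

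\begin{theorem}\label{thm.scalar}
Let $\varphi:E\to\R$, with $\#E=N$.
\begin{enumerate}
\item[(A)] \cite{F05,FIL2} If $\varphi$ has an interpolant of $C^m$ norm at most $1$ on each subset of at most $k^\sharp(m,n)$ points, then it has one of norm at most $C$ on $E$. The same holds for nonnegative interpolants.
\item[(B)] (Whitney; \cite{FIL2}) For $x\in E$, let $u_x$ have $C^m$ norm at most $1$. Suppose $|\da(J_xu_x-J_yu_y)(x)|\le|x-y|^{m-|\alpha|}$ for $|\alpha|<m$. Then some $u$ of norm at most $C$ has $J_xu=J_xu_x$ on $E$. If all $u_x\ge0$, we can take $u\ge0$.
\item[(C)] \cite{FK1,FK2} An interpolant of nearly least norm can be computed with $CN\log N$ one-time work and $C\log N$ work per query. With $CN\log N$ operations one can also compute, for each $x\in E$, a bounded number of linear inequalities in $(P,M)$ that describe $\{J_xu:u|_E=\varphi,\ \|u\|_{C^m}\le M\}$ up to a constant factor in $M$.
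\item[(D)] \cite{FJL} For $m=2$, among interpolants with values in a given interval, the least norm can be computed up to a constant factor, together with an interpolant of such norm, with the same work as in (C).
\end{enumerate}
\end{theorem}

\section{Reduction to a Lipschitz problem}\label{sec.red}

\subsection{The scalar data}

Fix finitely many charts $\phi:U_\phi\to H_\phi$ of $K$, each onto a Euclidean space or a closed coordinate half-space. Fix compact sets $K_\phi\subset U_\phi$ and $r_0>0$ so that, for each $y\in K$, the set $K\cap B(y,r_0)$ lies in some $K_\phi$. Multiplying $\phi$ by a cutoff gives a smooth map $\bar\phi:K\to H_\phi$ equal to $\phi$ on $K_\phi$.

The \emph{scalar data} of $f$ are the components of $f$ and of the maps $\bar\phi\circ f$. For the component that defines a half-space, we admit only nonnegative interpolants. For a scalar datum $\varphi$, let $\ell(\varphi)$ be the infimum of those $L\ge1$ for which an admissible interpolant $u$ satisfies
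\begin{equation}\label{eq.u}
|\da u|\le L^{|\alpha|}\qquad(1\le|\alpha|\le m).
\end{equation}
Let $\ell(f)$ be the largest of the $\ell(\varphi)$. Multiply $u$ by a cutoff that equals $1$ on $E$ and is supported within $1/L$ of $E$. Then $|u|\le C$, and \eqref{eq.u} still holds with $CL$ in place of $L$. So, after a dilation by $L$, condition \eqref{eq.u} amounts to a controlled bound on the $C^m$ norm.

\begin{lemma}\label{lem.ell}
\begin{enumerate}
\item[(A)] $\Lip(f)\le C\ell(f)$, and $\ell(f)\le C\max_{\#S\le k^\sharp}[f|_S]$.
\item[(B)] We can compute $\ell(f)$ up to a controlled factor with $CN^C$ operations.
\item[(C)] If $\partial K=\varnothing$ or $m=2$, we can compute a number $L\approx\ell(f)$, and interpolants \eqref{eq.u} of all the scalar data, with $CN\log N$ one-time work and $C\log N$ work per query.
\end{enumerate}
\end{lemma}

\begin{proof}
(A) The first bound holds because the components of $f$ are scalar data. For the second, dilate by $2\max_S[f|_S]$, compose the interpolants of the $f|_S$ with the maps $\bar\phi$, and apply Theorem \ref{thm.scalar}(A).

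(B) By Theorem \ref{thm.scalar}(A), $\ell(\varphi)\approx\max\ell(\varphi|_S)$ over the sets with $\#S\le k^\sharp$. We claim that $\ell(\varphi|_S)$ is comparable to the infimum of those $L\ge1$ for which there are polynomials $P_x$, $x\in S$, of degree less than $m$, with
\[
P_x(x)=\varphi(x),\qquad|\da P_x(x)|\le L^{|\alpha|}\ \ (\alpha\ne0),\qquad|\da(P_x-P_y)(x)|\le L^m|x-y|^{m-|\alpha|},
\]
and, in the nonnegative case, $P_x+L^m|\cdot-x|^m\ge0$ on $\R^n$. This condition is semialgebraic of bounded complexity, so the claim gives (B).

Necessity is Taylor's theorem. For sufficiency, dilate so that $L=1$. In the nonnegative case we may assume $P_x\ge0$ near $x$. This is automatic for $m\le2$, and for $m\ge3$ we add a tiny multiple of $|\cdot-x|^2$. Let $0\le\chi\le1$ be a cutoff equal to $1$ near $0$. For small $\delta$, the function $P_x+(1-\chi((\cdot-x)/\delta))|\cdot-x|^m$ is smooth and nonnegative, and its derivatives of order $m$ are controlled. Cut it off at unit distance from $x$ and apply Theorem \ref{thm.scalar}(B).

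(C) Let $m=2$. As in \eqref{eq.LK}, $\ell(\varphi)^2$ is comparable to one plus the least norm of an interpolant with values in $[-C,C]$, or in $[0,C]$. Theorem \ref{thm.scalar}(D) applies.

Let $\partial K=\varnothing$, so that there are no sign constraints. For $x\in E$, let $L_x$ be the infimum of those $L\ge1$ for which some interpolant of norm at most $L^m$ satisfies \eqref{eq.u} at the point $x$ for $|\alpha|<m$. Then $L_x\le C\ell(\varphi)$. Conversely, a partition of unity at scale $1/\max_xL_x$ shows that $\ell(\varphi)\le C\max_xL_x$. Theorem \ref{thm.scalar}(C) gives all the $L_x$ up to a controlled factor. Applied again after a dilation, it gives the interpolant.
\end{proof}

\subsection{Patching in charts}

\begin{lemma}\label{lem.patch}
There is a controlled $\eps_0>0$ with the following property. Let $L>\ell(f)$, and let $\Phi:\R^n\to K$ be $L$-Lipschitz with $|\Phi-f|\le\eps_0$ on $E$. Then $f$ has an extension $F:\R^n\to K$ with $[F]\le CL$.

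The derivatives of $F$ at a point $x$ are computed from those of the interpolants \eqref{eq.u} at $x$, and from the following data for a bounded number of nearby cubes $Q$ in a grid: the value of $\Phi$ at the center of $Q$, and whether $2Q$ meets $E$.
\end{lemma}

\begin{proof}
Dilate so that $L=1$. Divide $\R^n$ into closed cubes $Q$ of side $\eps_0$, with centers $x_Q$. For each $Q$ choose a chart $\phi_Q$ with $K\cap B(\Phi(x_Q),r_0)\subset K_{\phi_Q}$. If $2Q$ meets $E$, let $u_Q:\R^n\to H_{\phi_Q}$ be the interpolant \eqref{eq.u} of $\bar\phi_Q\circ f$. Otherwise let $u_Q$ be the constant $\phi_Q(\Phi(x_Q))$. For small $\eps_0$,
\[
u_Q=\phi_Q\circ f\ \text{ on }E\cap2Q,\qquad|u_Q-\phi_Q(\Phi(x_Q))|\le C\eps_0\ \text{ on }2Q,
\]
with $C$ independent of $\eps_0$.

Color the cubes with $3^n$ colors so that cubes of one color have disjoint doubles. Let $0\le\psi_Q\le1$ be a cutoff, equal to $1$ near $Q$ and supported in the interior of $2Q$. Put $F_0=\Phi$. Obtain $F_i$ from $F_{i-1}$ by setting
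\[
F_i=\phi_Q^{-1}\bigl(\psi_Qu_Q+(1-\psi_Q)\,\phi_Q\circ F_{i-1}\bigr)\quad\text{on }2Q
\]
for each $Q$ of color $i$. By induction, $|F_i-\Phi|\le C_i\eps_0$ with $C_i$ independent of $\eps_0$. So all $3^n$ steps are defined if $\eps_0$ is small.

Also by induction, on the cubes of color at most $i$, the map $F_i$ is $C^m$ with controlled derivatives and agrees with $f$ on $E$. Take $F=F_{3^n}$. To evaluate $F$ near a point of $Q$, we start from $\phi_Q^{-1}\circ u_Q$ and apply only the later steps.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.red}]
Clearly $[f|_S]\le[f]$ and $\cL(f)\le C[f]$. With Lemmas \ref{lem.ell}(A) and \ref{lem.patch}, this gives
\begin{equation}\label{eq.main}
[f]\approx\ell(f)+\cL(f)\approx\max_{\#S\le k^\sharp}[f|_S]+\cL(f).
\end{equation}
Now use \eqref{eq.LK}.
\end{proof}

\section{Tiles and the finiteness principle}\label{sec.tiles}

Fix a controlled $\eps>0$, small compared with $\eps_0$, and a finite $\eps$-net of $K$ that contains $*$. A \emph{flat tile} on a cell is a map $\Pi\circ P$, where $P$ is multiaffine and its values at the vertices form a subset of the net of diameter at most $5\sqrt n\,\eps$.

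\begin{lemma}\label{lem.flat}
Suppose $\Lip(f)\le\eps$, and let $A$ be the union of the unit cubes that meet $E$. With $CN\log N$ operations we can compute a map $g:A\to K$, made of flat tiles, with $|g-f|\le\eps_0$ on $E$. If $f$ has an $\eps$-Lipschitz extension $\R^n\to K$, then $g$ extends to $\R^n$ by flat tiles.
\end{lemma}

\begin{proof}
For each vertex $z$ of $A$, pick $x\in E$ with $|x-z|\le\sqrt n$, and let $g(z)$ be a net point within $\eps$ of $f(x)$. The values on one cell differ by at most $(2+3\sqrt n)\eps$, so they define a flat tile. If $\Phi$ is an $\eps$-Lipschitz extension, give each remaining vertex $z$ a net point within $\eps$ of $\Phi(z)$. The same bound then holds on every cell.
\end{proof}

We enlarge the supply of tiles as follows. Suppose that, for each map from the boundary of a cell to $K$, we select finitely many homotopy classes of extensions to the cell, relative to the boundary. The selection should be invariant under translations. A tile on a vertex is a net point. A tile on a higher cell is a flat tile, or a fixed Lipschitz representative of a selected class whose boundary map is made of tiles.

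There are finitely many tiles up to translation. So a \emph{tiled map} on $\R^n$, that is, a map that is a tile on each cell, has a controlled Lipschitz constant.

\begin{proof}[Proof of Theorem \ref{thm.fp} and Theorem \ref{thm.alg}(C)]
Let $K$ be $(n-1)$-connected. Then every boundary map extends, and we select one class for each. Dilate by a controlled multiple of $\ell(f)$, so that $\Lip(f)\le\eps$, and take $A$ and $g$ from Lemma \ref{lem.flat}. Use the constant $*$ on the cells disjoint from $A$. Fill the remaining $O(N)$ cells with tiles, in order of dimension.

Lemma \ref{lem.patch} now gives $[f]\le C\ell(f)$. By Lemma \ref{lem.ell}(A), this proves (B)$\Rightarrow$(A) in Theorem \ref{thm.fp}. By Lemma \ref{lem.ell}(C), it also proves Theorem \ref{thm.alg}(C); we keep the relevant cubes in sorted lists.

Conversely, let $g:S^j\to K$ be smooth and not null-homotopic, where $1\le j\le n-1$ and $S^j\subset\R^n$ is a unit sphere. Let $E_h$ be a finite $h$-net of $S^j$. Then $[g|_{E_h}]\to\infty$ as $h\to0$, since otherwise the Arzel\`a--Ascoli theorem would extend $g$ continuously to $\R^n$. On the other hand, a set $S$ of at most $k$ points of $S^j$ misses a cap of radius $c(k)$. The identity map on the complement of that cap extends to a smooth map $\R^n\to S^j$ with derivatives bounded by $C(k)$. Composing with $g$ shows that $[g|_S]$ is bounded independently of $h$. So (A) fails.
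\end{proof}

\section{The algorithm for tame ranges}\label{sec.alg}

In this section $n\ge2$ and $K$ is $n$-tame. By de Rham's theorem there is a closed $\R^r$-valued $1$-form $\theta$ on $K$ whose periods map $G$ onto $\Z^r$ with finite kernel. If $n\ge3$, then $\pi_{n-1}$ is finitely generated. In that case there is also a closed $\R^s$-valued $(n-1)$-form $\omega$ whose periods map $\pi_{n-1}$ onto $\Z^s$, with kernel the torsion subgroup. The integral of $\omega$ over a map on an oriented $(n-1)$-cell is called its \emph{flux}.

We use the maximum norm on $\R^r$ and $\R^s$. Let $C_*$ bound the integrals of $\theta$ and $\omega$ over flat tiles. We select the following classes of extensions:
\begin{itemize}
\item on edges, all classes with $|\int\theta|\le C_*+1$;
\item on cells of dimension $1<j<n-1$, all classes;
\item on $(n-1)$-cells, when $n\ge3$, all classes of flux at most $C_*+1$;
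\item on $n$-cells, one class, if there is any.
\end{itemize}
By tameness, each selection is finite.

\subsection{Testing for null-homotopy}

Let $n\ge3$, and let $q$ be the order of the torsion subgroup of $\pi_{n-1}$. Attach cells of dimension at least $n$ to $K$, so as to kill $q\pi_{n-1}$ and all homotopy groups of degree at least $n$. Call the result $Y$. The groups $\pi_j(Y)$ are finite for $j\ge2$.

\begin{lemma}\label{lem.null}
Given a finite connected union of cells $X$, and a tiled map $X\to K$ that lifts to $\tK$, we can decide in polynomial time whether the map is null-homotopic in $Y$.
\end{lemma}

\begin{proof}
The fibration $\widetilde Y\to Y_Z\to T^r$ is classified by a map from $T^r$ to $B\mathrm{Aut}(\widetilde Y)$, a space with finite homotopy groups. After shrinking $Z$ this map is null-homotopic, and $Y_Z\simeq T^r\times\widetilde Y$. Hence our map is null-homotopic in $Y$ if and only if the composite $X\to K_Z\to\widetilde Y$ is null-homotopic.

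By a theorem of Ellis \cite{Ell}, a connected space with finitely many nonzero homotopy groups, all finite, is equivalent to the classifying complex $\overline W\mathsf G$ of a simplicial group $\mathsf G$ with each $\mathsf G_j$ finite. Apply this to $\widetilde Y$. Fix a triangulation of $K_Z$ and a simplicial map that represents $K_Z\to\overline W\mathsf G$. There are finitely many tiles, so simplicial approximation on a fixed subdivision of the grid gives a simplicial map $X\to\overline W\mathsf G$. This map is null-homotopic if and only if it lifts to the contractible principal $\mathsf G$-bundle $W\mathsf G$.

Choose a reference lift of each simplex. A lift of the map then consists of an element $g_\sigma\in\mathsf G_j$ for each $j$-simplex $\sigma$, subject to equations $g_{d_i\sigma}=d_i(g_\sigma)\,c_{\sigma,i}$ with known $c_{\sigma,i}$. Each equation confines a pair of unknowns to a coset of a subgroup of $\mathsf G_j\times\mathsf G_{j-1}$. Systems of coset constraints over a fixed finite group are decidable in polynomial time \cite{FV}.
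\end{proof}

\subsection{Solving the problem at one scale}

\begin{lemma}\label{lem.scale}
Suppose $\Lip(f)\le\eps$. With $CN^C$ operations we can either certify that $f$ has no $\eps$-Lipschitz extension $\R^n\to K$, or compute a tiled map $\Phi:\R^n\to K$ with $|\Phi-f|\le\eps_0$ on $E$ that equals $*$ outside $CN^C$ cubes.
\end{lemma}

\begin{proof}
Take $A$ and $g$ from Lemma \ref{lem.flat}. We assume that $g$ has an extension $\hat g$ to $\R^n$ by flat tiles, and show that the steps below succeed. They do not use $\hat g$. If a step fails, Lemma \ref{lem.flat} gives the certificate.

The set $A$ has at most $w:=6^nN$ cells. By the pigeonhole principle, there is a grid of boxes of side $O(N^2)$, with integer vertices, whose walls stay at distance at least $w+1$ from $A$. Put $\Phi=*$ on the walls and on the boxes that miss $A$. We treat each other box $B$ separately, so we may assume $A\subset B$. Let $X_0=A\cup\partial B$, with $g=*$ on $\partial B$. Since $\hat g$ exists, $g:X_0\to K$ is null-homotopic.

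\paragraph{Step 1: edges.} Send the vertices outside $X_0$ to $*$. On each component of the union of $X_0$ and the vertices, choose a lift $\tilde g$ to $\tK$. Let $\Theta:\tK\to\R^r$ be a primitive of $\theta$. By changing the lift on a component, we can add any vector of $\Z^r$ to $\Theta\circ\tilde g$ there. We want $\Theta\circ\tilde g$ to change by at most $C_*+1$ along each edge outside $X_0$. In each coordinate this is a system of integer difference constraints, which the Bellman--Ford algorithm solves whenever it is solvable \cite{Sch}.

By rounding down, it suffices to find real shifts that achieve the bound $C_*$. These exist if the following holds for every simple cycle of edges in $B$: the integral of $g^*\theta$ over its edges in $X_0$ is at most $C_*$ times the number of its other edges. If the cycle misses $\partial B$, this follows from $\oint\hat g^*\theta=0$. If it misses $A$, the integral is zero. If it meets both, it has at least $w$ edges outside $X_0$, and the integral is at most $C_*w$.

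The chosen lifts determine a homotopy class on each remaining edge, and this class contains a tile. The resulting map lifts to $\tK$. It still extends continuously to $B$, because $\tilde g|_{X_0}$ is null-homotopic and $\tK$ is simply connected. If $n=2$, we fill the squares with tiles and stop. From now on $n\ge3$.

\paragraph{Step 2: cells of dimension $2,\dots,n-2$.} We fill these cells one at a time, in order of dimension. We maintain the property that the map extends to $B\to Y$. As $B$ is contractible, Lemma \ref{lem.null} tests this property. Since $Y$ is built from $K$ with cells of dimension at least $n$, some extension takes the next cell into $K$, and there it is homotopic to a tile. So one of finitely many tiles preserves the property.

\paragraph{Step 3: fluxes.} Call the cubes and the $(n-1)$-cells of $B$ \emph{free} if they are not contained in $X_0$. They are the vertices and the edges of a graph $\mathcal G$. For a set $U$ of free cubes, let $c(U)$ be the total outward flux of its cubes through faces in $X_0$. Let $e(U)$ be the number of edges of $\mathcal G$ that leave $U$. We claim that
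\begin{equation}\label{eq.cut}
|c(U)|\le C_*\,e(U).
\end{equation}
This is clear if $e(U)\ge w$. Otherwise, one of the $w$ outermost layers of cubes in $B$ contains no edge that leaves $U$. The layer is connected in $\mathcal G$, so it lies in $U$ or misses $U$. Stokes' theorem on $A$ shows that the total of $c$ over all free cubes is zero. So, passing to the complement if necessary, we may assume that the layer misses $U$. Let $U'$ be the part of $U$ enclosed by the layer. Then $c(U')=c(U)$, and each boundary face of $U'$ lies in $A$ or is counted by $e(U)$. Stokes' theorem for $\hat g$ on $U'$ gives \eqref{eq.cut}.

By \eqref{eq.cut} and the max-flow min-cut theorem, applied in each coordinate, there are real fluxes of size at most $C_*$ on the free faces such that each free cube has total outward flux zero. By Step 2, each free face admits an extension into $K$. The fluxes of its extensions fill a coset of $\Z^s$, and any choice of extensions gives each cube a total flux in $\Z^s$. By the integrality theorem for flows \cite{Sch}, there is a solution in these cosets of size at most $C_*+1$, and we can find it in polynomial time. We put a tile with the resulting flux on each free face.

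\paragraph{Step 4: cubes.} The lift from Step 1 extends over the faces. So the boundary of each free cube $Q$ defines a class $o(Q)\in\pi_{n-1}(\tK)$, and $o(Q)$ is a torsion class by Step 3. Changing the map on a free face adds a class to $o$ on one side and subtracts it on the other. Hence the sum of $o$ over a component of $\mathcal G$ does not depend on the maps on the free faces.

By Step 2, some choice of these maps makes every $o(Q)$ vanish in $Y$. So the sum lies in $q\pi_{n-1}$. That group is torsion-free, and therefore the sum is zero.

Take a spanning tree of each component and work from the leaves to the root. At each cube $Q$ other than the root, change the tile on the face toward its parent so that $o(Q)=0$. This does not alter the flux, so the required tile exists. At the end $o$ also vanishes at the root, and we fill all free cubes with tiles.
\end{proof}

\subsection{Proof of Theorem \ref{thm.alg}}

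The case $n=1$ is covered by Section \ref{sec.tiles} and Lemma \ref{lem.ell}. Let $n\ge2$. Use Lemma \ref{lem.ell} to compute $L_0\approx\ell(f)$ that exceeds both $\ell(f)$ and $\Lip(f)$. For $L=L_0,2L_0,4L_0,\dots$, dilate $E$ by $L/\eps$ and run Lemma \ref{lem.scale}. Stop at the first success.

Lemma \ref{lem.patch} then gives an interpolant with $[F]\le CL$. Conversely, either $L=L_0$, or the failure at $L/2$ shows that $\cL(f)\ge L/2$. So $L\approx[f]$ by \eqref{eq.main}. If $\partial K=\varnothing$ or $m=2$, Lemma \ref{lem.ell}(C) lets us answer queries.

It remains to bound the number of trials. Let $c>0$ be small. There is $\delta$ with $10^{-N^2-1}c\le\delta L_0\le c$ such that no distance between points of $E$ lies in $(\delta,10\delta]$. Then $E$ splits into clusters of diameter at most $\delta$, at mutual distances greater than $10\delta$.

Pick a point $a$ in each cluster. On $B(a,\delta)$, a McShane extension followed by $\Pi$ extends $f$ into $K$. Continue it radially so that it returns to $f(a)$ at radius $2\delta$, and then follows a path to $*$ by radius $3\delta$. Use $*$ elsewhere. This shows $\cL(f)\le C/\delta$, so $CN^2$ trials suffice. \qed

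\section{Set up for the hardness proofs}\label{sec.prelim}

\subsection{Label Cover}

An instance of Label Cover with alphabet $\Sigma$ is a directed graph with a map $\varpi_e:\Sigma\to\Sigma$ on each edge $e=(u,u')$. A labeling $a(\cdot)$ of the vertices \emph{satisfies} $e$ if $\varpi_e(a(u))=a(u')$.

\begin{theorem}[\cite{ALMSS,Raz}]\label{thm.LC}
For each $\delta>0$ there is a finite alphabet $\Sigma$ for which it is NP-hard to distinguish instances where some labeling satisfies every edge from instances where no labeling satisfies a fraction $\delta$ of the edges.
\end{theorem}

A family of subsets of $\Sigma$, whose members we call \emph{active}, is \emph{$q$-good} if $\Sigma$ is active, every active set contains an active singleton, and at most $q$ singletons are active.

\begin{lemma}\label{lem.decode}
\begin{enumerate}
\item[(A)] Suppose each vertex carries a $q$-good family. Suppose that, for each edge $e=(u,u')$, the set $\varpi_e^{-1}(b)$ is active at $u$ whenever $\{b\}$ is active at $u'$. Then some labeling satisfies a fraction $q^{-2}$ of the edges.
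\item[(B)] Let $\mu$ be an additive function from the subsets of $\Sigma$ to a torsion-free abelian group. If $\mu(\Sigma)\ne0$ and $\mu$ takes at most $q$ values, then $\{S:\mu(S)\ne0\}$ is $q^2$-good.
\end{enumerate}
\end{lemma}

\begin{proof}
For (A), label each vertex by a random active singleton. Every edge is satisfied by at least one pair of such labels. For (B), if a nonzero value is taken on $i$ singletons, its first $i$ multiples are distinct values of $\mu$. So $i\le q$.
\end{proof}

\begin{lemma}\label{lem.gap}
Fix $q$. Consider systems of equations
\begin{equation}\label{eq.sys}
\sum_{j\in C_e}\xi_j=1\qquad(e=1,\dots,I)
\end{equation}
in unknowns $\xi_1,\dots,\xi_J$, where $1\le\#C_e\le3$. It is NP-hard to distinguish systems with a solution in $\{0,1\}$ from systems with no real solution that takes at most $q$ distinct values.
\end{lemma}

\begin{proof}
Use Theorem \ref{thm.LC} with $\delta=(q+1)^{-4}$. Introduce an unknown $\mu_u(S)$ for each vertex $u$ and each nonempty $S\subset\Sigma$, and put $\mu_u(\varnothing)=0$. Require $\sum_i\mu_u(S_i)=1$ for each partition of $\Sigma$ into at most three parts. Require $\mu_u(\varpi_e^{-1}(b))+\mu_{u'}(\Sigma\setminus\{b\})=1$ for each edge and each $b$.

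A labeling that satisfies every edge gives a solution by unit point masses. In any solution, $\mu_u$ is additive, $\mu_u(\Sigma)=1$, and $\mu_u(\varpi_e^{-1}(b))=\mu_{u'}(\{b\})$. Now apply Lemma \ref{lem.decode}.
\end{proof}

\subsection{From complexes to finite sets}

A \emph{test} is a pair $(A,g)$, where $A$ is a finite union of cells and $g:A\to K$. We require that $g$ extend to a $K$-valued map on the $\frac18$-neighborhood of $A$, with controlled derivatives up to order $m$.

We say that \emph{dimension $n$ is hard} if there is a controlled $C_0$ with the following property. For every $R$, it is NP-hard to distinguish tests in which $g$ has a $C_0$-Lipschitz extension $\R^n\to K$ from tests in which it has no $R$-Lipschitz extension. For each $R$, the tests must be given cell by cell, using translates of finitely many maps.

\begin{lemma}\label{lem.sample}
If some dimension $n'\le n$ is hard, the conclusion of Theorem \ref{thm.hard} holds.
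\end{lemma}

\begin{proof}
Replacing $A$ by $A\times\{0\}$, we may assume $n'=n$. Let $h$ be the reciprocal of an integer, and put $E=A\cap h\Z^n$ and $f=g|_E$. The values of $f$ lie in a finite set that does not depend on the instance. A cutoff shows that $\ell(f)\le C$, independently of $h$. So, if $g$ has a $C_0$-Lipschitz extension, \eqref{eq.LK} and \eqref{eq.main} give $\|f\|_{C^m(E,K)}\le M$ with $M$ controlled.

Suppose $\|f\|_{C^m(E,K)}\le\kappa M$. Then $f$ has a $C\kappa$-Lipschitz extension $F$, and $|g-F|\le C\kappa h$ on $A$. Let $\psi$ be a McShane extension of $(g-F)|_A$. If $h$ is small in terms of $\kappa$, then $\Pi(F+\psi)$ is a $C'\kappa$-Lipschitz extension of $g$. Take $R=C'\kappa$.
\end{proof}

\section{Four reductions}\label{sec.four}

Throughout this section $R$ is given. An object is \emph{fixed} if it may depend on $R$ but not on the instance. The bound $C_0$ must not depend on $R$.

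Let $B_1\ni1$ be a finite symmetric generating set of $G$, and let $B_j=(B_1)^j$. We represent each $s\in B_1$ by a smooth loop $s:[0,1]\to K$ that is constant near its ends. A loop of length at most $j$, where $j\ge1$, represents an element of $B_{Cj}$.

A \emph{particle} is a smooth map from a $k$-dimensional ball to $K$ that equals $*$ near the boundary. It represents a class in $\pi_k$.

\subsection{An infinite commutator subgroup}\label{sec.group}

\begin{lemma}\label{lem.A}
If $[G,G]$ is infinite, dimension $3$ is hard.
\end{lemma}

The proof rests on a statement about groups. Fix an integer $R'$. A \emph{polymorphism} is a map $P:G^\Sigma\to G$ such that
\begin{itemize}
\item[(P1)] $P(xs)=P(x)s$ for $s\in B_1$, where $s$ multiplies every entry of $x$;
\item[(P2)] $P(x)^{-1}P(x')\in B_{R'}$ whenever $x_a^{-1}x'_a\in B_1$ for all $a\in\Sigma$.
\end{itemize}
For $s\in G$ and $S\subset\Sigma$, let $s^S\in G^\Sigma$ equal $s$ on $S$ and $1$ elsewhere.

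\begin{lemma}\label{lem.poly}
Suppose $[G,G]$ is infinite. There are $q$, $t\in G$ and $\Omega_0\subset G$, independent of $\Sigma$, such that $\{S:P(1)^{-1}P(t^S)\in\Omega_0\}$ is $q$-good for every polymorphism $P$.
\end{lemma}

\begin{proof}
We may assume $P(1)=1$. We will compose $P$ with a quotient map $G\to\bar G$, keep the letter $P$, and write $B$ for the image of $B_{R'}$. Put $c(x,y)=P(x)^{-1}P(xy)$. Applying (P1) and then (P2) at $xh$, we get
\begin{equation}\label{eq.conj}
c(x,y)\in hBh^{-1}\quad\text{if all entries of $y$ lie in }hB_1h^{-1}.
\end{equation}
If $y$ and $y'$ have disjoint supports, then
\begin{equation}\label{eq.square}
c(x,y)\,c(xy,y')=c(x,y')\,c(xy',y).
\end{equation}
A group is \emph{ICC} if every nontrivial conjugacy class in it is infinite. A finitely generated group with no nontrivial ICC quotient is virtually nilpotent \cite{DM,McL}. This leaves two cases.

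\paragraph{Case I: $G$ has a nontrivial ICC quotient $\bar G$.} We use Neumann's lemma \cite{Neu}: a group is not a union of finitely many cosets of subgroups of infinite index. Applied to centralizers, it shows that
\begin{equation}\label{eq.generic}
\text{for finite $X,X'\subset\bar G$, some $h$ has }h^{-1}(X\setminus\{1\})h\cap X'=\varnothing.
\end{equation}
We first claim that, for given $s$ and $S$,
\begin{equation}\label{eq.context}
c(x,s^S)=1\text{ holds for all, or for none, of the $x$ that equal $1$ on $S$}.
\end{equation}
Indeed, all the elements $c(x,s^S)$ lie in one finite set $X$. Choose $h$ by \eqref{eq.generic} with $X'=B^2$. Let $y$ equal $1$ on $S$ and have entries in $hB_1h^{-1}$. If $c(x,s^S)=1$, then \eqref{eq.conj} and \eqref{eq.square} give $c(xy,s^S)\in hB^2h^{-1}$. So $c(xy,s^S)=1$. Such $y$ generate $G^{\Sigma\setminus S}$, which proves \eqref{eq.context}.

Let $t\in B_1$ be nontrivial in $\bar G$. Call $S$ active if $P(t^S)\ne1$ in $\bar G$. Then $\Sigma$ is active by (P1). Changing one entry at a time and using \eqref{eq.context}, we see that every active set contains an active singleton. It remains to bound the number of active singletons.

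Call $X\subset G$ \emph{large} if $X^{-1}X$ generates a subgroup of finite index. By Neumann's lemma, every coloring of $G$ with $\#B$ colors has a large color class. Subgroups of finite index are finitely generated. So, by compactness, there is $L$ such that every such coloring of $B_L$ has a large color class. Let $\Omega$ be the set of those $w\in\bar G$ for which
\[
w^{-1}X^{-1}Xw\subset B^{2L}\quad\text{in $\bar G$, for some large }X\subset B_L.
\]
Only the identity centralizes a finite-index subgroup of $\bar G$, so $\Omega$ is finite. Choose $h\in G$ with $h^{-1}(B\setminus\{1\})h\cap\Omega=\varnothing$.

Let $\{a_1\},\{a_2\},\dots$ be the active singletons, and put $S_i=\{a_1,\dots,a_i\}$. The tuple $(P(s^{S_i}))_{s\in hB_L}$ ranges over a finite set whose size $q$ depends only on $G$ and $R'$. Suppose there are more than $q$ active singletons. Then two indices $i<j$ give the same tuple. Put $S=S_j\setminus S_i$. By \eqref{eq.context}, $P(s^S)=1$ for all $s\in hB_L$.

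For $z\in B_L$, let $x(z)$ equal $h$ on $S$ and $z$ elsewhere. Then $x(z)=(hz^{-1})^Sz$, so $P(x(z))=z$. Pick $a\in S$, and let $x'(z)$ be $x(z)$ with the entry at $a$ replaced by $th$. The tuple $x(z)h^{-1}$ equals $1$ at $a$, and $\{a\}$ is active. So (P1) and \eqref{eq.context} give
\[
P(x'(z))=z\,w(z),\qquad w(z)\in h^{-1}(B\setminus\{1\})h.
\]
Color $z$ by $w(z)$, and let $X$ be a large class, of color $w$. For $z,z'\in X$, property (P2) gives
\[
w^{-1}z^{-1}z'w=P(x'(z))^{-1}P(x'(z'))\in B^{2L}.
\]
Thus $w\in\Omega$, which contradicts the choice of $h$.

\paragraph{Case II: $G$ is virtually nilpotent.} We first find a quotient $\bar G$ with a torsion-free abelian normal subgroup $\Lambda$ that is not central. Take a torsion-free nilpotent normal subgroup of finite index, and let $Z_1\subset Z_2$ be the first two terms of its upper central series. Both $Z_1$ and $Z_2/Z_1$ are torsion-free. If $Z_1$ is not central in $G$, take $\Lambda=Z_1$. If $Z_2/Z_1$ is not central in $G/Z_1$, take $\Lambda=Z_2/Z_1$. Otherwise, $Z_1$ has infinite index because $[G,G]$ is infinite. Then there is $y\in Z_2\setminus Z_1$, and we take $\Lambda=\langle y,Z_1\rangle$.

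Write $\Lambda$ additively, and write $dv$ for the conjugate of $v\in\Lambda$ by $d$. Choose $\gamma\in B_1$ and $v\in\Lambda$ with $\gamma v\ne v$. Let $h\in G$ lie over $lv$, where $l$ is a large integer, and put $t=h\gamma h^{-1}$. In $\bar G$, the element $hdh^{-1}$ is the product of $l(v-dv)\in\Lambda$ and $d$. In particular it acts on $\Lambda$ as $d$ does.

For $x$ equal to $1$ on $S$, put
\[
\mu(x,S)=P(xt^S)v-P(x)v\in\Lambda.
\]
Let $y$ equal $1$ on $S$ and have entries in $B_1$. By \eqref{eq.conj} and \eqref{eq.square}, there are $b,b',d,d'\in B$ with
\[
c(x,t^S)=hdh^{-1},\qquad c(xy,t^S)=hd'h^{-1},\qquad c(x,y)=b',\qquad hdh^{-1}b=b'hd'h^{-1}.
\]
The last equation shows that $l\,[(v-dv)-b'(v-d'v)]\in B^4$. The bracket ranges over a finite set, so it vanishes once $l$ is large. Applying $P(x)$ to the bracket gives $\mu(x,S)=\mu(xy,S)$.

So $\mu(x,S)$ does not depend on $x$. It follows that $\mu(S):=P(t^S)v-v$ is additive. It takes at most $\#B$ values, and $\mu(\Sigma)=\gamma v-v\ne0$. Lemma \ref{lem.decode}(B) finishes the proof.
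\end{proof}

\begin{proof}[Proof of Lemma \ref{lem.A}]
Let $R'$ be a large controlled multiple of $R$. Take $q$ and $t$ from Lemma \ref{lem.poly}, and $\Sigma$ from Theorem \ref{thm.LC} with $\delta=q^{-2}$. Fix $\rho$ so large that every map $B_\rho^\Sigma\to G$ satisfying (P1) and (P2) agrees at all the points $t^S$ with a polymorphism. Such a $\rho$ exists by compactness: once $P(1)=1$, each $P(x)$ has finitely many possible values.

Given an instance of Label Cover, introduce unknowns $P_u(x)\in G$ for $x\in B_\rho^\Sigma$. Impose (P1) and (P2) on each $P_u$, and impose $P_{u'}(x)=P_u(x\circ\varpi_e)$ for each edge $e=(u,u')$. Rename the unknowns $g_1,\dots,g_J$. Each constraint is either \emph{rigid}, of the form $g_i^{-1}g_j=s\in B_1$, or \emph{soft}, of the form $g_i^{-1}g_j\in B_{R'}$. We discard the trivial constraints with $i=j$.

By Lemmas \ref{lem.poly} and \ref{lem.decode}(A), any solution yields a labeling that satisfies a fraction $q^{-2}$ of the edges. Conversely, a labeling that satisfies every edge gives the solution $P_u(x)=x_{a(u)}$. This solution lies in $B_\rho$, and it meets the soft constraints with $B_1$ in place of $B_{R'}$.

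\emph{The test.} Number the constraints $e=1,\dots,I$. Let $\Gamma\subset\R^3$ consist of the vertical segments $\{(j,0)\}\times[0,I]$ and one arc for each constraint. If the constraint $e$ involves $g_i$ and $g_j$, its arc is the polygonal path $(i,0)$, $(i,1)$, $(j,1)$, $(j,0)$ in the plane $x_3=e$. Dilate $\Gamma$ by a large fixed even integer $\lambda$. On the first leg of each arc, mark the unit segment that begins at the midpoint. For a rigid constraint, prescribe the loop $s$ on that segment. For a soft constraint, delete its interior. Prescribe $*$ everywhere else.

Suppose the test has an $R$-Lipschitz extension, and lift it to $\tK$. On the $j$th vertical segment the lift is a constant $g_j\tilde*$. These $g_j$ satisfy all the constraints.

Conversely, suppose we have a solution in $B_\rho$ with $g_i^{-1}g_j=s_e\in B_1$ for every constraint. Work first with the undilated $\Gamma$. Let $Q_e$ be the cube of side $\frac14$ centered at the midpoint of the first leg. Map $\Gamma\cup\bigcup Q_e$ to the finite Cayley graph $\Xi$ of $B_\rho$ as follows. The $j$th segment goes to $g_j$. Each $Q_e$ goes to the edge from $g_i$ to $g_j$, by an affine function $\beta_e:Q_e\to[0,1]$ of $x_2$. The map is locally constant on the rest of $\Gamma$.

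This map extends to a neighborhood of fixed width, with a fixed Lipschitz constant, because $\Xi$ is a finite polyhedron. The natural map $\Xi\to K$ lifts to $\tK$, so it is null-homotopic. Using a Lipschitz null-homotopy and a cutoff, we get a map $\R^3\to K$ with a fixed Lipschitz constant. It equals $s_e\circ\beta_e$ on $Q_e$, and $*$ on the rest of $\Gamma$.

After the dilation by a large $\lambda$, this map is $1$-Lipschitz. Inside $\lambda Q_e$, replace the dilated $\beta_e$ by a $C$-Lipschitz function into $[0,1]$ with the same boundary values, which rises linearly from $0$ to $1$ on the marked segment and is constant on the two remaining pieces of the leg. McShane's theorem provides such a function. The result is a $C_0$-Lipschitz extension of the test.
\end{proof}

\subsection{A class of infinite order}

\begin{lemma}\label{lem.B}
If $k\ge2$ and $\pi_k$ has an element of infinite order, dimension $k+2$ is hard.
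\end{lemma}

\begin{proof}
Let $\beta$ be a particle on $B(0,\frac12)\subset\R^k$ whose class has infinite order. Extend it by $*$. Choose a homomorphism $\deg:\pi_k\to\Q$ with $\deg\beta=1$. We reduce from Lemma \ref{lem.gap}, using coordinates $(x,y)\in\R^k\times\R^2$.

Given the system \eqref{eq.sys}, put $Q_j=4je_1+(-1,1)^k$. Let $\Gamma_e\subset\R^k$ be the comb formed by the segment from $4e_2$ to $4e_2+4Je_1$ and the segments from $4je_1$ to $4je_1+4e_2$, for $j\in C_e$. Put $U_e=\Gamma_e+(-1,1)^k$. Let $W$ be an integer box that contains all these sets in its interior.

Put $T=4J+4$ and $y_e=(3Te,T)$. Let $Y_0=[0,3TI]\times\{0\}$ and $Y_e=\{3Te\}\times[0,T]$. The test prescribes
\begin{itemize}
\item the constant $*$ on $(W\setminus\bigcup_jQ_j)\times Y_0$ and on each $\partial U_e\times Y_e$;
\item the map $\beta(x-4e_2)$ on each $\overline{U_e}\times\{y_e\}$.
\end{itemize}

Let $F$ be an $R$-Lipschitz extension. For $y\in Y_0$, the map $F(\cdot,y)$ on $Q_j$ defines a class in $\pi_k$ that does not depend on $y$. Let $\xi_j$ be its degree. By the Arzel\`a--Ascoli theorem, $R$-Lipschitz maps on a cube of side $2$ represent finitely many classes. So the $\xi_j$ take at most $q=q(R)$ values. The class of $F(\cdot,y)$ on $U_e$ is constant along $Y_e$. Comparing the two ends of $Y_e$ gives $\sum_{j\in C_e}\xi_j=1$.

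Conversely, let $\xi$ be a solution in $\{0,1\}$. For $y$ outside the disjoint discs $B(y_e,T)$, let $F(\cdot,y)$ consist of copies of $\beta$ centered at the points $4je_1$ with $\xi_j=1$, and let it equal $*$ elsewhere. Each $C_e$ contains exactly one such $j$. As $|y-y_e|$ decreases from $T$ to $0$, move that copy along $\Gamma_e$ to $4e_2$, at speed at most $1$. The copies never meet, and we obtain a $C_0$-Lipschitz extension.
\end{proof}

\subsection{A Hurewicz kernel of positive rank}\label{sec.C}

In this subsection and the next, we assume that
\begin{equation}\label{eq.stand}
[G,G]\text{ is finite},\qquad k\ge2,\qquad\pi_j\text{ is finite for }1<j<k.
\end{equation}
By Serre's Hurewicz theorem \cite{Ser}, the groups $H_j(\tK)$ are finite for $0<j<k$, and $\pi_k\to H_k(\tK)$ has finite kernel and cokernel. The ring $\Z[Z]$ is Noetherian and $K_Z$ is compact, so $\pi_k$ is a finitely generated $\Z[Z]$-module.

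Let $O$ be the ball of radius $\frac18$ about the center of the unit cube of $\R^k$. Suppose $\tau:T^k\to K$ is smooth and equals $*$ at the origin and on $O$. We view $\tau$ as a periodic map on $\R^k$. For $w\in\pi_k$, let $\tau_w$ be $\tau$ with a fixed particle of class $w$ inserted in each translate of $O$. We take $\tau_0=\tau$.

\begin{lemma}\label{lem.pattern}
Assume \eqref{eq.stand}. Suppose $\pi_k$ has finite torsion subgroup, and the kernel of $\pi_k\to H_k(K;\Z)$ is infinite. Then there are $\tau$ as above and $v,v'\in\pi_k$ such that
\begin{enumerate}
\item[(A)] $\tau_*\Z^k$ is central in $G$ and acts trivially on $\pi_k$;
\item[(B)] $v'-v$ has infinite order;
\item[(C)] $\tau_{v'}$ and $\tau_v$ are freely homotopic as maps $T^k\to K$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose some $\gamma\in G$ acts nontrivially on $\pi_k\otimes\Q$. Then take $\tau\equiv*$, a class $v$ whose image in $\pi_k\otimes\Q$ is moved by $\gamma$, and $v'=\gamma v$.

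Otherwise $\pi_k$ is a finitely generated abelian group, and $G$ acts on it through a finite group. Shrink $Z$ so that it acts trivially on $\pi_j$ for $j\le k$. Give $T^r$ its product cell structure. After further shrinking, $K_Z\to T^r$ has a homotopy section over the $k$-skeleton, since the obstructions have finite order.

Suppose the obstruction on every $(k+1)$-cell had finite order. After shrinking again, there would be a section over the $(k+1)$-skeleton. Then the first map in Serre's exact sequence
\[
H_{k+1}(K_Z;\Q)\to H_{k+1}(T^r;\Q)\to H_k(\tK;\Q)\to H_k(K_Z;\Q)
\]
would be onto, and the last map would be injective. Its image is fixed by $G/Z$, so it injects into $H_k(K;\Q)$. The Hurewicz kernel would then be a torsion group, hence finite. This contradicts our hypothesis.

So there is a map from the $k$-skeleton of $T^k\times S^1$ to $K$ whose obstruction on the top cell has infinite order. Let $\tau$ be its restriction to $T^k$, deformed into the form required above. Cut $T^k\times S^1$ along $T^k$. Inserting a suitable class $v'$ of infinite order into one of the two copies of $\tau$ cancels the obstruction. Filling the top cell gives a homotopy from $\tau_{v'}$ to $\tau$. Take $v=0$.
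\end{proof}

\begin{lemma}\label{lem.C}
Under the hypotheses of Lemma \ref{lem.pattern}, dimension $k+1$ is hard.
\end{lemma}

\begin{proof}
We reduce from Lemma \ref{lem.gap}, using coordinates $(x,t)\in\R^k\times\R$. Let $\lambda$ be a large fixed multiple of $J$. For $0\le j\le J$, put $z_j=3\lambda je_1$ and $D_j=z_j+[0,\lambda]^k$. Put
\[
W=[-\lambda,3\lambda(J+1)]\times[-\lambda,2\lambda]^{k-1},\qquad w_e=v-v'-(\#C_e)\,v.
\]
Let $T$ be a sufficiently large polynomial in $\lambda$ and $J$, and put $t_e=2Te$.

\emph{The test.} Prescribe $\tau(x)$ on $W\times\{0\}$ and on $\partial W\times[0,t_I]$. Prescribe $*$ on the \emph{wires} $\{z_j\}\times[1,t_I]$, for $j\ge1$. At time $t_e$, prescribe
\begin{itemize}
\item $\tau_v$ on $D_j$, for $j\in C_e$;
\item $\tau_{w_e}$ on $D_0$;
\item $\tau$ on the rest of $W$, except in the \emph{gaps}.
\end{itemize}
The gaps consist of the remaining points at $\ell^\infty$-distance less than $1$ from some $D_j$ with $j\in C_e$, or from some $z_j$ with $j\ge1$. Their volume is at most $C(\lambda^{k-1}+J)$. At time $t_e$, the region outside the gaps, the wires, and the cubes $D_j$ with $j\in C_e$ is connected to $\partial W$. We call it the \emph{background}; it contains $D_0$.

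\emph{From an extension to a solution.} Let $\mathcal E=(\R^k\times\tK)/\Z^k$, where $\Z^k$ acts on $\tK$ through $\tau_*$. This is a bundle over $T^k$ with fiber $\tK$. Since $H_{k+1}(T^k)=0$, Serre's exact sequence shows that $H_k(\tK;\R)$ injects into $H_k(\mathcal E;\R)$. So there is a closed $k$-form $\Omega$ on $\mathcal E$ with $\langle v'\rangle-\langle v\rangle=1$. Here $\langle w\rangle$ is the change in the integral of $\Omega$ over the graph of the lift $\tilde\tau$ when one particle of class $w$ is inserted. It is additive in $w$.

Let $F$ be an $R$-Lipschitz extension. Lift it so that $\tilde F=\tilde\tau$ on $W\times\{0\}$. For $U\subset W$, let $\Delta(U)$ be the integral of $\Omega$ over the graph of $\tilde F(\cdot,t_e)|_U$, minus the same integral for $\tilde\tau$. By Stokes' theorem, $\Delta(W)=0$. We compute the contributions.

The background contributes $\lambda^k\langle w_e\rangle=-\lambda^k(1+(\#C_e)\langle v\rangle)$.

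On the $j$th wire, $\tilde F=g_j\tilde\tau(z_j)$ for some $g_j\in G$. The wire is at distance $1$ from $W\times\{0\}$, and $\tau_*\Z^k$ is central. So $g_j$ lies in a fixed finite set. For $j\in C_e$, the cube $D_j$ is attached to the wire, so $\tilde F=g_j\tilde\tau_v$ there. By centrality, the graph of $g_j\tilde\tau_v$ in $\mathcal E$ is periodic. Hence $\Delta(D_j)=\lambda^k(\langle v\rangle+\xi_j)$, where $\xi_j$ depends only on $g_j$.

Over the gaps, the graph of $\tilde F$ stays in a fixed compact subset of $\mathcal E$. So the gaps contribute at most $C(R)(\lambda^{k-1}+J)$ in absolute value.

Adding up, we find that $|\sum_{j\in C_e}\xi_j-1|\le C(R)J/\lambda$. The $\xi_j$ lie in a fixed finite set. So they solve \eqref{eq.sys} exactly, once $\lambda/J$ is large.

\emph{From a solution to an extension.} Let $\xi$ be a solution in $\{0,1\}$. Let $\Psi(x,s)$, $0\le s\le1$, be a smooth periodic homotopy from $\tau_{v'}$ to $\tau_v$. We describe $F(\cdot,t)$ as time passes, starting from $\tau$.

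For each $j$ with $\xi_j=1$, let $0\le\chi_j\le1$ be a bump supported in $B(z_j,\frac18)$, with $\chi_j(z_j)=1$. During $0\le t\le1$, use $\Psi(x,t\chi_j(x))$ on that ball. Call the map at time $1$ the \emph{rest state}. It equals $*$ at every $z_j$.

Now suppose each translate of $O$ holds a particle. A \emph{move} takes two translates that are adjacent in the direction $e_1$ and changes their classes from $(b,b')$ to $(b-w,b'+w)$. By Lemma \ref{lem.pattern}(A), a move can be done by a homotopy supported within $\frac14$ of the segment between the two centers. As $k\ge2$, this region avoids the balls $B(z_j,\frac18)$. We only need classes that are sums of at most eight terms $\pm v$, $\pm v'$. So there are finitely many moves up to translation, and each takes unit time with a controlled Lipschitz constant.

Fix $e$, and start from the rest state. Let $j\in C_e$. By polynomially many moves, carry one class from each unit cube of $D_0$ to the corresponding cube of $D_j$. The class is $v'$ if $\xi_j=1$, and $v$ otherwise. Exactly one $j\in C_e$ has $\xi_j=1$. So, when this has been done for all $j\in C_e$, each cube of $D_0$ is left with the class $w_e$.

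For the index $j\in C_e$ with $\xi_j=1$, the map near $D_j$ is now $\Psi(x,\chi_j(x))$. Deform $\chi_j$ linearly to a cutoff that equals $1$ on $D_j$ and is supported within $\frac18$ of $D_j$. The result is the map prescribed at time $t_e$. We carry out this process during $[t_e-T,t_e]$, and reverse it during $[t_e,t_e+T]$. The wires have the value $*$ throughout. With $F=\tau$ outside $W$ and for $t\le0$, we obtain a $C_0$-Lipschitz extension.
\end{proof}

\subsection{Infinite torsion}

\begin{lemma}\label{lem.D}
Assume \eqref{eq.stand}. If $\pi_k$ has infinite torsion subgroup, dimension $k+1$ is hard.
\end{lemma}

\begin{proof}
The torsion subgroup is a finitely generated $\Z[Z]$-module, so it has finite exponent. Hence $\mathsf M=\{w\in\pi_k:pw=0\}$ is infinite for some prime $p$. As $\mathsf M$ is finitely generated over $\F_p[Z]$, there are $\gamma\in Z$ and $v\in\mathsf M$ such that $v,\gamma v,\gamma^2v,\dots$ are linearly independent over $\F_p$. Thus $v\ne0$ in the vector space
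\[
\mathsf V=\mathsf M\otimes_{\F_p[\gamma]}\F_p(\gamma).
\]
The group $G$ acts on $\mathsf V$, because $\gamma$ is central.

\emph{The equations.} Take $\Sigma$ from Theorem \ref{thm.LC} with $\delta=r^{-2}$, where $r$ is the rank of $Z$. Let $R'$ be a large controlled multiple of $R$. Since $\#B_j\le Cj^r$, we can fix $L$ with
\begin{equation}\label{eq.growth}
\lfloor L/(r+1)\rfloor^{r+1}>\#B_{R'L}.
\end{equation}
For each vertex $u$ and each $x\in\{0,\dots,L\}^\Sigma$, introduce an unknown $g_{u,x}\in G$. Write $\mu_u(S)=g_{u,x}v-v$, where $x$ is the indicator function of $S$. Impose
\begin{equation}\label{eq.tors}
\begin{gathered}
g_{u,x}v-v=\sum_{a\in\Sigma}\ \sum_{0\le i<x_a}\gamma^i\mu_u(\{a\}),\\
\mu_u(\Sigma)=\gamma v-v,\qquad\mu_u(\varpi_e^{-1}(b))=\mu_{u'}(\{b\})\quad\text{for }e=(u,u').
\end{gathered}
\end{equation}
A labeling that satisfies every edge gives the solution $g_{u,x}=\gamma^{x_{a(u)}}$.

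Conversely, suppose \eqref{eq.tors} holds in $\mathsf V$, with all unknowns in $B_{R'L}$. Then each $\mu_u$ is additive, and $\mu_u(\Sigma)\ne0$. Suppose $\mu_u(\{a\})\ne0$ for $r+1$ labels $a$. For each of them, the $L$ vectors $\sum_{i<l}\gamma^i\mu_u(\{a\})$, $1\le l\le L$, are independent over $\F_p$. We can greedily pick $\lfloor L/(r+1)\rfloor$ vectors from each list so that all the picked vectors are independent. Then the first line of \eqref{eq.tors} takes more than $\#B_{R'L}$ values, by \eqref{eq.growth}. This is impossible. So the families $\{S:\mu_u(S)\ne0\}$ are $r$-good, and Lemma \ref{lem.decode}(A) applies.

Rename the unknowns $g_1,\dots,g_J$, and now let $e=1,\dots,I$ index the equations. Each equation reads
\begin{equation}\label{eq.lin}
v_{e,0}+\sum_{j\in C_e}g_jv_{e,j}=0,
\end{equation}
where $\#C_e$ has a fixed bound and the $v_{e,j}$ lie in a fixed finite subset of $\F_p[\gamma]v$.

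\emph{The test.} Fix a large integer $\nu$, and then a much larger integer $\lambda$. We use the test from Lemma \ref{lem.C}, with $\tau\equiv*$ and with three changes. At time $t_e$, each cube $D_j$ with $j\in C_e\cup\{0\}$ holds a single particle of class $\gamma^\nu v_{e,j}$, dilated by the factor $\lambda$. The gaps have width $L$ instead of $1$. The wires begin at time $\lambda$. For large $\lambda$, the prescribed maps have controlled derivatives.

Let $F$ be an $R$-Lipschitz extension, lifted so that $\tilde F=\tilde*$ on $W\times\{0\}$. On the $j$th wire, $\tilde F=g_j\tilde*$. At each time $t_e$, some wire point $z_j$ is joined to the background by a segment of length at most $L$, for every $j\ge1$. So $g_j\in B_{R'L}$.

The map $\tilde F(\cdot,t_e)$ on $W$ is null-homotopic relative to $\partial W$. Let $y_e\in\mathsf M$ be the left side of \eqref{eq.lin}. Erase the particles at time $t_e$, replacing each by its constant boundary value. This changes the homology class of the map by $-\gamma^\nu y_e$. The new map takes its values within distance $CRL$ of $\tilde*$. So its class lies in a finitely generated subgroup of $H_k(\tK)$ that does not depend on $\nu$, on $\lambda$, or on the instance.

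The preimage of that subgroup in $\pi_k$ is finitely generated, so it has finitely many torsion elements. Thus $\gamma^\nu y_e$ lies in a finite set independent of $\nu$. The element $y_e$ also lies in a finite set independent of $\nu$. If $y\ne0$ in $\mathsf V$, the elements $\gamma^\nu y$ are all distinct. So, for large $\nu$, we must have $y_e=0$ in $\mathsf V$. We have obtained a solution of \eqref{eq.tors} in $\mathsf V$, with unknowns in $B_{R'L}$.

Conversely, suppose $g_j=\gamma^{i_j}$ solves \eqref{eq.lin} in $\mathsf M$, with $0\le i_j\le L$. Represent $\gamma$ by a smooth $1$-periodic curve $\gamma(s)$ with $\gamma(0)=*$. We repeat the construction in Lemma \ref{lem.C} on the grid $\lambda\Z^k$, letting each step take time $\lambda$.

The rest state equals $\gamma(i_j\chi_j(x))$ near $z_j$. Here $\chi_j$ is a bump supported within distance $L$ of $z_j$, with $\chi_j(z_j)=1$ and $|\nabla\chi_j|\le C/L$. Moves carry the class $\gamma^{i_j+\nu}v_{e,j}$ from $D_0$ to $D_j$, for $j\in C_e$. By \eqref{eq.lin}, this leaves $\gamma^\nu v_{e,0}$ in $D_0$.

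Choose a homotopy $\Psi_j(x,s)$ from the particle of class $\gamma^{i_j+\nu}v_{e,j}$ in $D_j$ to the prescribed particle, equal to $\gamma(i_js)$ outside the ball that holds them. The map near $D_j$ is now $\Psi_j(x,\chi_j(x))$. Deform $\chi_j$ linearly to a cutoff that equals $1$ on $D_j$, vanishes beyond the gap, and has gradient at most $C/L$. This gives the prescribed map at time $t_e$. Then reverse the process.

The moves and the homotopies $\Psi_j$ come from a fixed finite list. So, after dilation in space and time by a large $\lambda$, their Lipschitz constants are controlled. The cutoffs are constant in $x$ on the balls that hold the particles. Elsewhere they contribute at most $Ci_j/L\le C$. We obtain a $C_0$-Lipschitz extension.
\end{proof}

\section{Proofs of Theorem \ref{thm.hard} and Corollary \ref{cor.torus}}\label{sec.end}

\begin{proof}[Proof of Theorem \ref{thm.hard}]
By Lemma \ref{lem.sample}, it suffices to find a hard dimension $n'\le n$. If $[G,G]$ is infinite, use Lemma \ref{lem.A}.

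Otherwise, since $K$ is not $n$-tame, there is a least $k$ with $2\le k\le n-1$ and $\pi_k$ infinite. Then \eqref{eq.stand} holds. If $\pi_k$ has infinite torsion subgroup, use Lemma \ref{lem.D}. If not, $\pi_k$ has an element of infinite order. When $k\le n-2$, use Lemma \ref{lem.B}. When $k=n-1$, the only remaining way for tameness to fail is that the Hurewicz kernel in degree $k$ is infinite, and Lemma \ref{lem.C} applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor.torus}]
A homotopy torus is $n$-tame for all $n$, so Theorem \ref{thm.alg} applies to it. If $[G,G]$ is infinite, or if some $\pi_j$ with $j\ge2$ is infinite, Theorem \ref{thm.hard} applies for all large $n$. It remains to show that $K$ is a homotopy torus when all these groups are finite.

In that case the reduced homology groups of $\tK$ are finite. Shrink $Z$ so that $K_Z$ is orientable. Since $K_Z$ has the rational homology of $T^r$, we have $\dim K=r$.

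Suppose $\tK$ is not contractible. Then there are a prime $p$ and a largest $j>0$ with $H_j(\tK;\F_p)\ne0$. Shrink $Z$ so that it acts trivially on this finite group. The Serre spectral sequence of $K_Z\to T^r$ then gives $H_{r+j}(K_Z;\F_p)\ne0$, which is impossible in dimension $r$.

So $K$ is aspherical, and $G$ is torsion-free. The finite group $[G,G]$ is therefore trivial. Hence $G\cong\Z^r$ and $K\simeq T^r$.
\end{proof}

\end{document}
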